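\documentclass{amsart}

\usepackage{amsmath,amsfonts,amssymb}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\PP}[1]{\mathbb{CP}^{#1}}
\newcommand{\RP}[1]{\mathbb{RP}^{#1}}
\newcommand{\mE}{\mathcal{E}}
\newcommand{\mH}{\mathcal{H}}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\ncl}[1]{\langle\!\langle #1\rangle\!\rangle}

\newtheorem{thm}{Theorem}[section]
\newtheorem{dfn}[thm]{Definition}
\newtheorem{lma}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{rmk}[thm]{Remark}

\title[The Lagrangian knot problem is unsolvable]%
{The Lagrangian knot problem in dimension four is unsolvable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
No algorithm classifies Lagrangian surfaces up to Lagrangian isotopy in $\RR^4$ or in any closed symplectic 4-manifold. We also determine which groups are fundamental groups of complements of Lagrangian spheres in closed simply-connected symplectic 4-manifolds, and construct one such manifold in which no algorithm classifies homologous Lagrangian spheres up to symplectomorphism.
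\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Given a closed surface and a symplectic 4-manifold, the \emph{Lagrangian knot problem} \cite{EP} asks for a classification of the Lagrangian embeddings of the first in the second. One may work up to \emph{Lagrangian isotopy}, meaning isotopy through Lagrangian embeddings, or up to ambient symplectomorphism. Holomorphic curves have settled several cases. Write $\DD_n$ for the monotone $n$-point blow-up of $\PP{2}$.

\begin{thm}[Hind \cite{Hi}, Evans \cite{Ev}]
Homologous Lagrangian spheres in the monotone $S^2\times S^2$, or in $\DD_2$, $\DD_3$ or $\DD_4$, are Lagrangian isotopic.
\end{thm}

\begin{thm}[Borman--Li--Wu \cite{BLW}]\label{BLWthm}
Homologous Lagrangian spheres in a symplectic rational surface are related by a symplectomorphism.
\end{thm}

\begin{thm}[Dimitroglou Rizell--Goodman--Ivrii \cite{DGI}]
Any two Lagrangian tori in $\RR^4$, in $\PP{2}$ or in the monotone $S^2\times S^2$ are Lagrangian isotopic.
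\end{thm}

Uniqueness can fail in the following ways:

\begin{itemize}
\item \textbf{Spheres:} Seidel \cite{Sei99} used Dehn twists to produce spheres which are smoothly isotopic but not Lagrangian isotopic. In rational surfaces with $c_1\cdot[\omega]>0$, homologous spheres always differ by Dehn twists and isotopy \cite{LLW}.
\item \textbf{Tori:} Vidussi \cite{Vid} and Fintushel--Stern \cite{FS} found homologous Lagrangian tori in simply-connected manifolds which are not smoothly isotopic. Auckly \cite{Auc} distinguished such tori by the fundamental groups of their complements.
\end{itemize}

These examples leave room for a general classification with more elaborate invariants. We show that there is none. Fix a finitely presented group $K$ with unsolvable word problem. The letter $u$ stands for a word in its generators and $1$ for the empty word.

\begin{thm}\label{isothm}
There is a closed connected surface $N$ with the following property. Let $M$ be a connected symplectic 4-manifold with finitely generated fundamental group, for example $\RR^4$ or a Del Pezzo surface. Then an explicit rule assigns to each word $u$ a Lagrangian copy $N_u\subset M$ of $N$ so that:
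\begin{itemize}
\item if $u=1$ in $K$ then $N_u$ is Lagrangian isotopic to $N_1$,
\item if $u\neq 1$ in $K$ then $\pi_1(M\setminus N_u)\not\cong\pi_1(M\setminus N_1)$.
\end{itemize}
In particular, no algorithm decides whether $N_u$ and $N_1$ are Lagrangian isotopic.
\end{thm}

The surface $N$ is non-orientable and has large genus. Spheres are far more rigid, but once we leave the rational surfaces of theorem \ref{BLWthm} they cannot be classified either.

\begin{thm}\label{spherethm}
There is a closed simply-connected symplectic 4-manifold $X$ and an explicit rule assigning to each word $u$ a Lagrangian sphere $\Lambda_u\subset X$, all in one homology class, so that:
\begin{itemize}
\item if $u=1$ in $K$ then a symplectomorphism of $X$ takes $\Lambda_u$ to $\Lambda_1$,
\item $X\setminus\Lambda_u$ is simply-connected if and only if $u=1$ in $K$.
\end{itemize}
In particular, no algorithm decides whether $\Lambda_u$ and $\Lambda_1$ are related by a symplectomorphism, by a diffeomorphism or by a homeomorphism.
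\end{thm}

The same construction gives a Lagrangian counterpart of Kervaire's description of higher-dimensional knot groups \cite{Ker}.

\begin{thm}\label{groupthm}
A group $G$ is the fundamental group of the complement of a Lagrangian sphere in a closed simply-connected symplectic 4-manifold if and only if $G$ is finitely presented and contains an element $\iota$ such that:
\begin{itemize}
\item $\iota^2=1$ and $G$ is the normal closure of $\iota$,
\item the map $H_3(\ZZ/2;\ZZ)\rightarrow H_3(G;\ZZ)$ induced by $\iota$ is zero.
\end{itemize}
\end{thm}

For example $SL_2(\FF_{16})$ occurs and the alternating group $A_5$ does not. The conditions are already necessary for smoothly embedded spheres of square $-2$, so being Lagrangian imposes nothing further on the group.

\begin{rmk}
The input to the decision problem is finite in both cases: $N_u$ is specified by a polygonal loop and $\Lambda_u$ by a matching path in a fixed Lefschetz fibration. We do not prove that the Lagrangian \emph{isotopy} problem is unsolvable for spheres, and the isotopies in theorem \ref{isothm} are not claimed to be Hamiltonian.
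\end{rmk}

Each of theorems \ref{isothm} and \ref{spherethm} has two halves. We must impose a chosen relation on the fundamental group of the complement. We must also show that the resulting Lagrangian depends only on a group element and not on the word which spells it. For theorem \ref{isothm} we attach a thin Lagrangian torus along a loop, and homotopies of the loop become Lagrangian isotopies. For theorem \ref{spherethm} we drag a fibre of a Lefschetz fibration across a matching sphere and then form a symplectic sum along that fibre. Relations in the group become relations in the mapping class group, and these become symplectomorphisms.

Unsolvability is known for smooth knots in higher dimensions \cite{NW} and for problems about knot groups \cite{GGS}. Seidel \cite{Sei08} and McLean \cite{McL} proved unsolvability results for Liouville and Stein manifolds of higher dimension. We borrow several ideas:
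\begin{itemize}
\item Lagrangian surgery is due to Polterovich \cite{Pol}, and non-orientable Lagrangians in $\RR^4$ go back to Givental \cite{Giv}. The passage to a Wirtinger presentation of a central extension is taken from Simon \cite{Sim}.
\item Killing loops by sums along tori is Gompf's technique \cite{Gom}. For closing up Lefschetz fibrations with commutators see \cite{EKKOS}, and for absorbing the twisting of a fibre sum into the monodromy see \cite{Aur}.
\item The subgroup in lemma \ref{slides} is Mihailova's fibre product \cite{Mih}. The condition on $H_3$ enters through a theorem of Galatius and Randal-Williams \cite{GRW}.
\end{itemize}

The plan of the paper is as follows:
\begin{itemize}
\item Section \ref{prelim} collects the group theory and reduces theorems \ref{spherethm} and \ref{groupthm} to a single statement, theorem \ref{realthm}.
\item Section \ref{thin} introduces thin tori and proves theorem \ref{isothm}.
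\item Section \ref{mcg} studies mapping classes which preserve a homomorphism to $G$.
\item Section \ref{lefschetz} builds a symplectic Lefschetz fibration from these classes.
\item Section \ref{realprf} proves theorem \ref{realthm}.
\end{itemize}

\section{Preliminaries}\label{prelim}

We write $[x,y]=xyx^{-1}y^{-1}$ and use $\ncl{\cdot}$ for normal closure. Homology has integer coefficients unless others are shown.

\subsection{Admissible groups}

\begin{dfn}
A pair $(G,\iota)$ is \emph{admissible} if it satisfies the conditions of theorem \ref{groupthm}.
\end{dfn}

Since $\RP{3}\subset\RP{\infty}$ generates $H_3(\ZZ/2)$, the last condition says that $\iota_*[\RP{3}]=0$ in $H_3(G)$.

\begin{lma}
If $(G,\iota)$ is admissible then $G$ is perfect.
\end{lma}
\begin{proof}
Otherwise $H_1(G)=\ZZ/2$, generated by $\iota$. The composite $\ZZ/2\rightarrow G\rightarrow H_1(G)$ is then an isomorphism, so $\iota_*$ is injective on $H_3$.
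\end{proof}

\begin{lma}\label{kummer}
If $\iota$ is an involution in $SL_2(\FF_{16})$ then $(SL_2(\FF_{16}),\iota)$ is admissible.
\end{lma}
\begin{proof}
The group is simple and its involutions are all conjugate. The unipotent upper triangular matrices form a subgroup $(\ZZ/2)^4$. Remove neighbourhoods of the sixteen singular points from $T^4/\pm 1$. The result has sixteen boundary components $\RP{3}$, and its fundamental group consists of the maps $x\mapsto v\pm x$ of $\RR^4$ with $v\in\ZZ^4$. Send such a map to $v$ modulo 2. The generators of the sixteen boundary groups go to the sixteen elements of $(\ZZ/2)^4$. The boundary is null-homologous, so $15\,\iota_*[\RP{3}]=0$ in $H_3(SL_2(\FF_{16}))$. We also have $2\,\iota_*[\RP{3}]=0$.
\end{proof}

\begin{rmk}
The complexification of $A_5\subset SO(3)$ restricts on an involution to the sum of a trivial representation and two sign representations. This has $c_2\neq 0$ in $H^4(\ZZ/2)$. Dually $H_3(\ZZ/2)\rightarrow H_3(A_5)$ is non-zero, so $A_5$ is not admissible.
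\end{rmk}

\subsection{A test group}

We use the following embedding lemma (\cite{Mil}, lemma 3.6): if $A$ is a finitely presented group and $1\neq y\in A$ then $A$ embeds in a finitely presented group which is the normal closure of $y$.

\begin{prp}\label{test}
There is an admissible pair $(G,\iota)$ with $K\subset G$ and elements $z_1,z_2\in G$ such that, for $w_u=z_2^{-1}[u,z_1]$, the group
\[G/\ncl{[\iota,w_u]}\]
is trivial if $u=1$ in $K$ and non-abelian otherwise.
\end{prp}
\begin{proof}
Put $A=K*\langle z\rangle*SL_2(\FF_{16})$ and let $\iota$ be an involution in the last factor. Embed $A$ in a finitely presented group $\Gamma$ which is the normal closure of $[\iota,z]$. Let $G=\Gamma_1*_{\langle\iota\rangle}\Gamma_2$ be the amalgam of two copies of $\Gamma$. Write $z_i\in\Gamma_i$ for the copies of $z$ and regard $K$ as a subgroup of $\Gamma_1$. Then $G=\ncl{\iota}$, and $(G,\iota)$ is admissible by lemma \ref{kummer}.

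With $v=[u,z_1]$, the relation $[\iota,w_u]=1$ reads $v\iota v^{-1}=z_2\iota z_2^{-1}$. If $u=1$ this says $[\iota,z_2]=1$. That kills $\Gamma_2$, hence $\iota$, hence $\Gamma_1$. If $u\neq 1$ then $v$ is a non-trivial element of $K*\langle z_1\rangle$. The subgroups $\langle\iota,v\iota v^{-1}\rangle\subset\Gamma_1$ and $\langle\iota,z_2\iota z_2^{-1}\rangle\subset\Gamma_2$ are then both $\ZZ/2*\ZZ/2$. The quotient is the amalgam of $\Gamma_1$ and $\Gamma_2$ over them, so it contains $\Gamma$.
\end{proof}

\subsection{Killing loops}

\begin{lma}[Gompf \cite{Gom}]\label{kill}
Let $(Z,\omega)$ be a closed symplectic 4-manifold, $U\subset Z$ an open set and $T_1,\ldots,T_k\subset U$ disjoint Lagrangian tori. Suppose each $T_i$ has non-zero intersection number with some closed oriented surface in $U$. Then $(Z,\omega)$ can be modified inside $U$ to give a closed symplectic manifold $Z'$ such that, for any closed surface $C$ disjoint from $U$,
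\[\pi_1(Z'\setminus C)=\pi_1(Z\setminus C)/\ncl{\pi_1(T_1),\ldots,\pi_1(T_k)}.\]
\end{lma}
\begin{proof}
A generic combination $\eta$ of Thom forms of the given surfaces is supported in $U$ and has non-zero integral over every $T_i$. After adding exact forms supported near the tori, $\eta$ restricts to an area form on each. For small $\epsilon$ the form $\omega+\epsilon\eta$ is symplectic and makes the tori symplectic. Along each torus take the symplectic sum with a rescaled rational elliptic surface. The complement of a regular fibre in that surface is simply-connected, so van Kampen's theorem gives the formula.
\end{proof}

\subsection{Reformulation for spheres}

\begin{thm}\label{realthm}
Let $(G,\iota)$ be admissible and fix a finite generating set of $G$. There is a closed simply-connected symplectic 4-manifold $X$ and an explicit rule assigning to each word $w$ in the generators a Lagrangian sphere $L_w\subset X$ so that:
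\begin{enumerate}
\item the spheres $L_w$ are all homologous,
\item $\pi_1(X\setminus L_w)\cong G/\ncl{w}$,
\item if $w=w'$ in $G$ then a symplectomorphism of $X$ takes $L_w$ to $L_{w'}$.
\end{enumerate}
\end{thm}

\begin{proof}[Proof of theorem \ref{spherethm}]
Apply theorem \ref{realthm} to the pair of proposition \ref{test} and set $\Lambda_u=L_{[\iota,w_u]}$. If $u=1$ in $K$ then $w_u=w_1$ in $G$.
\end{proof}

\begin{proof}[Proof of theorem \ref{groupthm}]
For sufficiency take the empty word in theorem \ref{realthm}. Conversely, a Lagrangian sphere has square $-2$, so its exterior is a compact oriented manifold with boundary $\RP{3}$. Let $G$ be the fundamental group of the exterior and $\iota$ the meridian. Then $G$ is finitely presented, $\iota^2=1$ and $\iota_*[\RP{3}]=0$. Finally $G/\ncl{\iota}$ is the fundamental group of the ambient manifold, which is trivial.
\end{proof}

\section{Thin tori}\label{thin}

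\subsection{Surgery along a loop}

Identify $\RR^4$ with $\CC^2$ and put $j(\zeta_1,\zeta_2)=(-\overline{\zeta}_2,\overline{\zeta}_1)$, so that $(v,jv)$ is a unitary basis for every unit vector $v$. Let $L\subset\CC^2$ be a closed Lagrangian surface, possibly disconnected.

\begin{dfn}
An embedded oriented loop $\gamma$ is \emph{adapted} to $L$ if it meets $L$ in a non-empty finite set of points, called \emph{crossings}, near each of which $L$ is an affine plane and $\gamma$ is a straight segment orthogonal to it.
\end{dfn}

A small Lagrangian isotopy makes $L$ affine near any given point, so adapted loops are plentiful. Parametrise $\gamma$ by arclength and consider the map
\[(t,p,z)\mapsto\gamma(t)+p\,i\gamma'(t)+z\,j\gamma'(t),\qquad p\in\RR,\ z\in\CC.\]
The pullback of the symplectic form agrees with $dt\wedge dp+\frac{i}{2}dz\wedge d\overline{z}$ along the circle $\{p=z=0\}$, and agrees with it exactly over the straight segments. Moser's method, applied with the fibrewise radial primitive of the difference, corrects the map to a symplectic embedding of a neighbourhood of the circle. The correction depends smoothly on $\gamma$ and is the identity near the crossings. For small $\epsilon$ the \emph{thin torus} $T$ is the image of $\{p=0,\ |z|=\epsilon\}$. It is Lagrangian.

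Suppose there is a crossing at $t=0$. The plane $L$ is orthogonal to $\gamma'$, so it contains $i\gamma'$. After rotating $z$ by a constant we therefore have $L=\{t=0,\ z\in\RR\}$ nearby. Thus $T$ meets $L$ transversely at the two points $(0,0,\pm\epsilon)$, and for local orientations these have opposite signs. There are no intersections away from the crossings.

Fix Lagrangian surgeries \cite{Pol} at the two points of this model for $\epsilon=1$, with $L$ as the first branch at both, and rescale them for other $\epsilon$. Performing them at every crossing turns $L\cup T$ into an embedded Lagrangian surface $L(\gamma)$. Its Lagrangian isotopy class does not depend on the small number $\epsilon$.

\begin{lma}\label{homotopy}
Suppose two adapted loops $\gamma_0$, $\gamma_1$ have the same crossings and agree near them, and that their remaining arcs are homotopic relative to their endpoints in $\CC^2\setminus L$. Then $L(\gamma_0)$ and $L(\gamma_1)$ are Lagrangian isotopic.
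\end{lma}
\begin{proof}
A generic homotopy of arcs in a 4-manifold is an isotopy. So there is a smooth family $\gamma_s$ of adapted loops, constant near the crossings. By compactness one small $\epsilon$ works for all $s$, and $L(\gamma_s)$ is the isotopy.
\end{proof}

\subsection{The complement}

Let $\hat{\gamma}$ be the loop obtained by pushing $\gamma$ off $L$ in the direction of $\mathrm{Im}\,z$ near each crossing. Choose a basepoint on $\hat{\gamma}$. For a crossing $x$ let $\mu_x$ be a meridian of $L$ at $x$, joined to the basepoint along $\hat{\gamma}$.

\begin{lma}\label{relation}
The group $\pi_1(\CC^2\setminus L(\gamma))$ is the quotient of $\pi_1(\CC^2\setminus L)$ by the relations
\[\mu_x^2=1,\qquad \mu_x=\mu_y,\qquad [\mu_x,\hat{\gamma}]=1,\]
where $x$ and $y$ range over the crossings.
\end{lma}
\begin{proof}
Push $T$ off $L$ along with $\gamma$ to get a smooth torus $\hat{T}$. In a neighbourhood $S^1\times B^3$ of $\hat{\gamma}$ this torus is the product of $S^1$ with an unknot. So by van Kampen's theorem, removing $\hat{T}$ from $\CC^2\setminus L$ adds one generator $\nu$, its meridian, and one relation $[\nu,\hat{\gamma}]=1$.

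We return from $\hat{T}$ to $T$ by one finger move at each crossing $x$. This adds the relation $[\nu,\mu_x]=1$ and no others \cite{Cas}. At either of the two new double points the local group of the complement is $\ZZ^2$, generated by $\nu$ and $\mu_x$.

Surgery replaces two transverse discs in a small ball by an annulus which is smoothly modelled on $\{\zeta_1\zeta_2=\delta\}$. It therefore changes the local group to $\ZZ$, imposing $\nu=\mu_x$ if the annulus is compatible with the local orientations and $\nu=\mu_x^{-1}$ if not. All transverse pairs of Lagrangian planes are linearly equivalent, and reversing the orientation of one plane changes both the sign of the intersection and the compatibility. Our two double points have opposite signs, so each relation occurs once. Now eliminate $\nu$.
\end{proof}

The proof also shows that $L(\gamma)$ is non-orientable.

\begin{lma}\label{wirtinger}
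Suppose a group has generators $\mu_1,\ldots,\mu_n$, $n\geq 2$, and is defined by the relations $\mu_i^2=1$ and finitely many relations of the form $\mu_i=v\mu_kv^{-1}$. Suppose these include one with $k=1$ for every $i>1$. Then the group is $\pi_1(\CC^2\setminus L)$ for a closed connected Lagrangian surface $L$, and the $\mu_i$ are meridians.
\end{lma}
\begin{proof}
Begin with $n$ product tori in disjoint balls. The group of the complement is free on their meridians $\mu_1,\ldots,\mu_n$. We impose the relations one at a time. For the relation $\mu_i=v\mu_kv^{-1}$ take an adapted loop with a crossing $x$ on the $i$th torus and a crossing $y$ on the $k$th. Choose the arc from $x$ to $y$ so that $\mu_x=\mu_i^{\pm1}$ and $\mu_y=v\mu_k^{\pm1}v^{-1}$. Choose the returning arc so that $\hat{\gamma}$ is null-homotopic. By lemma \ref{relation}, surgery along this loop imposes exactly the given relation and $\mu_i^2=1$. It also joins the two tori. At the end every torus is joined to the first and every $\mu_i$ has square 1.
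\end{proof}

\subsection{Proof of theorem \ref{isothm}}

Take $(G,\iota)$ from proposition \ref{test}. Since $G=\ncl{\iota}$ is finitely presented, it has a presentation $\langle\mu_1,\ldots,\mu_n\mid r_1,\ldots,r_\ell\rangle$ in which $\mu_1=\iota$ and $\mu_i=v_i\mu_1v_i^{-1}$ holds in $G$ for certain words $v_i$. Define
\[\widetilde{G}=\langle\mu_1,\ldots,\mu_n\mid \mu_i^2=1,\ \mu_i=v_i\mu_1v_i^{-1},\ \mu_i=r_k\mu_ir_k^{-1}\rangle.\]
The kernel of $\widetilde{G}\rightarrow G$ is normally generated by the $r_k$, so it is central. Also $H_1(\widetilde{G})=\ZZ/2$. Lemma \ref{wirtinger} gives a connected Lagrangian surface $L$ with $\pi_1(\CC^2\setminus L)=\widetilde{G}$.

Fix words in the $\mu_i$ for $z_1$, $z_2$ and the generators of $K$. This makes $w_u=z_2^{-1}[u,z_1]$ an element of $\widetilde{G}$. Fix a crossing $x$ with $\mu_x=\mu_1$ and polygonal loops representing the generators. By concatenating these we obtain an adapted loop $\gamma_u$, with $x$ as its only crossing, such that $\hat{\gamma}_u$ represents $w_u$. Put $N_u=L(\gamma_u)$. These surfaces are connected and non-orientable with Euler characteristic $\chi(L)-4$, so they are all copies of one surface $N$. By lemma \ref{relation},
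\[\pi_1(\CC^2\setminus N_u)=G_u:=\widetilde{G}/\ncl{[\mu_1,w_u]}.\]
This is a central extension of $G/\ncl{[\iota,w_u]}$.

If $u=1$ in $K$ then the word $u$ is central in $\widetilde{G}$, so $w_u=z_2^{-1}=w_1$ in $\widetilde{G}$. By lemma \ref{homotopy}, $N_u$ is Lagrangian isotopic to $N_1$. In this case $G_u$ is abelian, hence equal to $\ZZ/2$. If $u\neq 1$ then $G_u$ is non-abelian. This proves the theorem for $\RR^4$.

All the loops and homotopies can be kept inside one ball containing $L$. Rescale this ball into a Darboux chart of $M$. Then $\pi_1(M\setminus N_u)=\pi_1(M)*G_u$. The minimal number of generators is additive under free products by Grushko's theorem, so it distinguishes $u\neq 1$ from $u=1$.\qed

\section{Mapping classes preserving a homomorphism}\label{mcg}

For the rest of the paper $(G,\iota)$ is any admissible pair. We write $t_c$ for the class of the positive Dehn twist in a curve $c$.

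\subsection{A bordism invariant}

Let $S$ be a compact connected oriented surface with one boundary circle, based on the boundary. Let $\rho:\pi_1(S)\rightarrow G$ be a surjection which kills the boundary. Write $\Mod(S,\rho)$ for the group of mapping classes $f$, relative to the boundary, with $\rho\circ f_*=\rho$.

Cap $S$ with a disc and form the mapping torus of such an $f$. Its fundamental group maps to $G$, by $\rho$ on the fibre and trivially on the circle through the basepoint. Let $\beta(f)\in H_3(G)$ be the image of its fundamental class. To \emph{stabilise} $(S,\rho)$ is to take the boundary connected sum with a one-holed torus on which $\rho$ is trivial. This does not change $\beta$.

\begin{prp}\label{commutators}
If $\beta(f)=0$ then, after finitely many stabilisations, $f$ is a product of commutators in $\Mod(S,\rho)$.
\end{prp}
\begin{proof}
Consider the moduli space of connected oriented surfaces with one boundary circle and a $\pi_1$-surjective map to $BG$ which is constant on the boundary. We apply \cite{GRW}, theorem 1.5, in dimension two with tangential structure $BSO(2)\times BG$. It says that the Pontryagin--Thom map from the homotopy colimit of these spaces under stabilisation to $\Omega^{\infty}(MTSO(2)\wedge BG_+)$ is a homology isomorphism.

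The components of the diffeomorphism group of $S$ and of the space of maps to $BG$, both relative to the boundary, are contractible. So the component of $(S,\rho)$ in the moduli space is a classifying space for $\Mod(S,\rho)$. Hence
\[\varinjlim H_1(\Mod(S,\rho))\cong\pi_1(MTSO(2)\wedge BG_+).\]

The spectrum $MTSO(2)$ has one cell in each even dimension from $-2$ upwards, and the $0$-cell is attached by the Hopf map. So $\pi_{-2}=\ZZ$ and $\pi_{-1}=0$. Moreover $\pi_1=0$, by the case $G=1$ and the perfectness of mapping class groups of large genus \cite{Pow}. Since $G$ is perfect, the only non-zero term of total degree one in the Atiyah--Hirzebruch spectral sequence is $H_3(G;\pi_{-2})$. The edge homomorphism to $H_3(G)$ is therefore injective. It is the Hurewicz map followed by the Thom isomorphism and projection to $BG$, so it sends the class of $f$ to $\beta(f)$.
\end{proof}

\begin{lma}\label{A1}
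Let $E$ be a Lefschetz fibration over a disc $\Delta$ with closed fibre $B$ and two critical points, both having vanishing cycle $a$. Let $L$ be the matching sphere. Then $\pi_1(E\setminus L)=\pi_1(B)/\ncl{a^2}$, and $a$ is a meridian of $L$.
\end{lma}
\begin{proof}
Let $A$ be an annulus around $a$. Then $E$ is the union of $(B\setminus A)\times\Delta$ and a fibration by annuli. The latter is the Milnor fibre $\{xy=z^2-1\}$, a disc bundle over $L$ of Euler number $-2$. The complement of $L$ in it has fundamental group $\ZZ/2$. The curve $a$ generates this group, because it bounds a thimble meeting $L$ once transversely. Now apply van Kampen's theorem.
\end{proof}

\subsection{The surface}

Since $G$ is perfect and finitely generated, there is a surface $S^+$ with one boundary circle $a$ and a surjection $\pi_1(S^+)\rightarrow G$ sending $a$ to $\iota$. Double $S^+$ along $a$ and remove a disc from the second half, which we call $S^-$. The result is a surface $S_0=S^+\cup_aS^-$. Its fundamental group $F$ is free, and folding gives a homomorphism $\rho_0:F\rightarrow G$. This kills $\partial S_0$ and is surjective on each of $\pi_1(S^{\pm})$.

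Take the boundary connected sum of two copies $S_1$, $S_2$ of $S_0$. Remove a disc $D_i$ from the interior of $S_i^-$ for $i=1,2$ and join the two holes by a tube. Call the result $S$. From now on $a$ denotes the copy of $a$ in $S_1$; it separates $S$.

Let $m$ be the core circle of the tube. Let $d$ be a simple loop which runs from the basepoint to $D_1$, over the tube and back from $D_2$, avoiding $S_1^+$ and $S_2^+$. Then
\[\pi_1(S)/\ncl{m}=F*F*\langle d\rangle.\]
Write $x_1$, $x_2$ for the two copies of $x\in F$. Define $\rho:\pi_1(S)\rightarrow G$ by
\[\rho(m)=\rho(d)=1,\qquad\rho(x_1)=\rho(x_2)=\rho_0(x).\]

Sliding the foot $D_i$ of the tube around loops in $S_i$ gives a homomorphism $P_i$ from $F$ to the mapping class group of $S$. Here we use a framing of $S_0$ to control the rotation of the foot. The images of $P_1$ and $P_2$ commute because their supports are disjoint. Modulo $\ncl{m}$ both act trivially on $F*F$, and
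\begin{equation}\label{slideaction}
P_1(x)(d)=x_1^{-1}d,\qquad P_2(x)(d)=d\,x_2.
\end{equation}
Also $t_aP_1(x)t_a^{-1}$ equals $P_1(t_a(x))$ up to a power of $t_m$, and $t_m$ commutes with $t_a$ and all the slides.

Let $h_1,\ldots,h_s$ be the following mapping classes:
\begin{itemize}
\item $t_m$,
\item $P_1(x)P_2(x)$, for $x$ in a free basis of $F$,
\item $P_1(r)$, for $r$ in a finite set of normal generators of $\ker\rho_0$.
\end{itemize}
Let $\mH_0$ be the group they generate, and let $\mH$ be generated by $\mH_0$ and $t_a$.

\begin{lma}\label{slides}
$P_1(x)\in\mH$ for every $x\in F$, and $P_1(x)\in\mH_0$ if $\rho_0(x)=1$.
\end{lma}
\begin{proof}
The set of $x$ with $P_1(x)\in\mH_0$ is a subgroup containing the chosen normal generators of $\ker\rho_0$. It is normal, because $P_1(y)P_2(y)$ conjugates $P_1(x)$ to $P_1(yxy^{-1})$. This proves the second claim.

The set $F'$ of $x$ with $P_1(x)\in\mH$ is a subgroup which contains $\ker\rho_0$ and is invariant under $t_a$. The twist $t_a$ fixes $\pi_1(S^-)$ and conjugates $\pi_1(S^+)$ by $a^{\pm1}$. Given $g\in G$ choose $x^{\pm}\in\pi_1(S^{\pm})$ with $\rho_0(x^{\pm})=g^{\pm1}$. Then $x^+x^-\in\ker\rho_0$ and
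\[\rho_0(t_a(x^+x^-))=\iota\cdot g\iota g^{-1}.\]
Hence $\rho_0(F')$ contains all products of two conjugates of $\iota$. These generate a subgroup of index at most two, which is $G$ since $G$ is perfect. So $F'=F$.
\end{proof}

\begin{lma}\label{null}
The classes $t_a^2,h_1,\ldots,h_s$ lie in $\Mod(S,\rho)$, and $\beta$ vanishes on them.
\end{lma}
\begin{proof}
They preserve $\rho$ by (\ref{slideaction}) and because $\rho(a^2)=1$. Let $\hat{S}$ be $S$ capped with a disc.

By lemma \ref{A1}, $\rho$ extends over the exterior of the matching sphere in a Lefschetz fibration with fibre $\hat{S}$. This exterior is a bordism over $BG$ between the mapping torus of $t_a^2$ and $\RP{3}$. Thus $\beta(t_a^2)=\pm\iota_*[\RP{3}]=0$.

Attach a 2-handle to $\hat{S}\times[0,1]$ along $m$ to get a cobordism $V$ from $\hat{S}$ to a surface $\hat{S}'$. The homomorphism $\rho$ extends over $V$. Each $h_j$ extends to a diffeomorphism of $V$ whose restriction to $\hat{S}'$ is isotopic to the identity relative to the capping disc. The mapping torus of the extension is a bordism over $BG$ from the mapping torus of $h_j$ to $\hat{S}'\times S^1$. On the latter the map to $BG$ factors through $\hat{S}'$, so $\beta(h_j)=0$.
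\end{proof}

By proposition \ref{commutators} we may stabilise $S$ until $t_a^2$ and all the $h_j$ are products of commutators in $\Mod(S,\rho)$. We do so without changing notation. Lemma \ref{slides} and (\ref{slideaction}) remain valid.

\section{A Lefschetz fibration}\label{lefschetz}

Let $R$ be a surface of genus two with one boundary circle and put $B=S\cup R$. Let $e_1,e_1^*$ and $e_2,e_2^*$ be dual pairs of curves in two disjoint handles of $R$. Extend $\rho$ trivially over $R$.

Choose an area form $\sigma$ on $B$ and a primitive $\theta$ for it on $S$. Let $\mE$ be the group of diffeomorphisms $h$ of $B$, supported in the interior of $S$, such that $h^*\theta=\theta+d\kappa$ on $S$ for a function $\kappa$ vanishing near $\partial S$. Moser's theorem and the flux homomorphism give two standard facts:
\begin{itemize}
\item every mapping class of $S$ has a representative in $\mE$,
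\item two elements of $\mE$ in the same class differ by a Hamiltonian diffeomorphism.
\end{itemize}
Choose representatives $h_j\in\mE$ for the classes $h_j$. Let $\tau$ be a model symplectic Dehn twist in $a$. The closed form $\tau^*\theta-\theta$ is supported near the separating curve $a$ and $\partial S$ is connected, so $\tau\in\mE$.

The aim of this section is the following proposition, which is proved in sections \ref{form}--\ref{moving}.

\begin{prp}\label{block}
There is a closed symplectic 4-manifold $X_1$ containing a symplectic product $B\times D$, where $D$ is a disc, and a Lagrangian sphere $L$ disjoint from it. Identify $B$ with the central fibre. Then:
\begin{enumerate}
\item $\pi_1(X_1\setminus(L\cup B))\cong G$, and the inclusion of a parallel copy of $B$ induces $\rho$. A meridian of $B$ is trivial and a meridian of $L$ is conjugate to $\iota$.
\item There are symplectomorphisms $f_0,f_1,\ldots,f_s$ of $X_1$ which restrict on $B\times D$ to $\tau\times\id,\ h_1\times\id,\ldots,h_s\times\id$. For $j\geq 1$, $f_j$ fixes $L$.
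\item If $f$ lies in the group generated by $f_0,\ldots,f_s$ then $f(L)$ is homologous to $L$ in $X_1\setminus(B\times D)$.
\end{enumerate}
\end{prp}

\subsection{The symplectic form}\label{form}

Call a $B$-bundle with a closed 2-form $\Omega$ \emph{flat} if it is locally isomorphic to a product on which $\Omega$ is the pullback of $\sigma$.

\begin{lma}\label{cap}
Suppose the class of $h\in\mE$ is a product of $k\geq 1$ commutators in $\Mod(S,\rho)$. Let $C$ be a surface of genus $k$ with one boundary circle. There is a $B$-bundle over $C$ with monodromy in $\Mod(S,\rho)$, and a closed 2-form $\Omega$ on it which is positive on the fibres, such that:
\begin{itemize}
\item the part with fibre $R$ is the product $R\times C$, with $\Omega=\sigma$,
\item near $\partial C$ the bundle is flat with holonomy $h$.
\end{itemize}
\end{lma}
\begin{proof}
The hypothesis provides the smooth bundle. On the part with fibre $S$, the flat form near $\partial C$ has a primitive equal to $\theta$ near $\partial S$. Namely, take $\theta+d(\chi\kappa)$ on $S\times[0,1]$, where $h^*\theta=\theta+d\kappa$ and $\chi$ rises from 0 to 1 along the interval. Over the rest of $C$ take the form $\theta$ in local trivialisations which are standard near $\partial S$. Patch these 1-forms using a partition of unity on $C$, and let $\Omega$ be the exterior derivative of the result. On each fibre $\Omega$ is a convex combination of positive area forms. Near $\partial S$ it equals $\sigma$, so it extends over $R\times C$.
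\end{proof}

Let $\Pi$ be a sphere with $2s+4$ holes and a basepoint $q$. Choose a standard system of simple loops at $q$ around the holes. Form the flat $B$-bundle over $\Pi$ whose holonomies around these loops are
\[\tau,\ \tau,\ \tau^{-2},\ h_1,\ h_1^{-1},\ \ldots,\ h_s,\ h_s^{-1},\ \id.\]
This is possible because the product of these maps is the identity. Fill in the holes as follows:
\begin{itemize}
\item Over each of the first two, insert the standard Lefschetz fibration over a disc with one critical point, vanishing cycle $a$ and monodromy $\tau$ (\cite{Sei03}, section 1). It is a product outside a neighbourhood of $a$. We pull it back by a radial self-map of the disc to make it flat near the boundary.
\item Over the last, insert the product bundle over a one-holed torus.
\item Over each of the others, insert a bundle from lemma \ref{cap}.
\end{itemize}
The pieces of the base of the second and third kinds are called \emph{caps}.

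We obtain a Lefschetz fibration $\pr:X_0\rightarrow P$ over a closed surface, with a closed 2-form $\Omega$. If $\alpha$ is a sufficiently large area form on $P$ then $\Omega+\pr^*\alpha$ is symplectic, by Thurston's argument.

Choose a disc $\Delta\subset P$ containing the two critical values and no caps, and disjoint from $q$ and from the loops around the caps. Parallel transport over $\Delta$ matches the two vanishing cycles exactly, since $\tau(a)=a$. So the two thimbles over a path in $\Delta$ form a Lagrangian sphere $L$.

In every cap choose standard curves $g_i,g_i'$, one dual pair for each handle. Consider the tori
\[e_1\times g_i,\qquad e_2\times g_i'\]
in the product region $R\times P$. Over the last cap the whole bundle is a product; write $g,g'$ for its pair of curves. There we add:
\begin{itemize}
\item the product of $e_2^*$ with a parallel copy of $g'$,
\item the products of $m$, $d$, $e_1^*$ and the standard curves in the stabilising handles of $S$ with distinct parallel copies of $g$.
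\end{itemize}
All these tori are Lagrangian. They are disjoint, because the fibre curves used over copies of $g_i'$ lie in the second handle of $R$ and the other fibre curves avoid it. Each meets once a torus over the same cap, namely the product of dual curves. Let $X_1$ be the result of applying lemma \ref{kill}, with $U$ the preimage of the interiors of the caps. Nothing changes over $\Pi\cup\Delta$. Over a small disc $D$ centred at $q$ we have a symplectic product $B\times D$.

\subsection{The fundamental group}

Over $P^{\circ}=P\setminus(\Delta\cup\{q\})$, the manifold $X_0$ is a surface bundle with a section through a point of $R$. Its fundamental group is $\pi_1(B)\rtimes\pi_1(P^{\circ})$. By lemma \ref{A1}, gluing in $\pr^{-1}(\Delta)\setminus L$ kills $a^2$ and the loop around $\Delta$, and makes $a$ a meridian of $L$.

The tori kill all the $g_i$ and $g_i'$. Hence they kill the loops around the caps, and so also the loop around $q$, which is the meridian of $B$. It follows that $\pi_1(X_1\setminus(L\cup B))$ is the quotient of $\pi_1(B)$ by:
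\begin{itemize}
\item $a^2$, $m$, $d$ and the curves in $R$ and in the stabilising handles,
\item the elements $y^{-1}h_*(y)$, for $y\in\pi_1(B)$ and $h$ in the monodromy group over $P^{\circ}$.
\end{itemize}
That monodromy group lies in $\Mod(S,\rho)$, so all these elements lie in $\ker\rho$.

Conversely, the first set of relations leaves a quotient of $F*F$. The monodromy group contains each $h_j$. By (\ref{slideaction}), the relations $d=h_j(d)$ say that $x_1=x_2$ for all $x\in F$, and that $r_1=1$ for each chosen normal generator $r$ of $\ker\rho_0$. The quotient is therefore $F/\ker\rho_0=G$. This proves part (1) of proposition \ref{block}.

\subsection{Moving the fibre}\label{moving}

Let $\lambda_0\subset\Pi$ be the chosen loop with holonomy $\tau$ around the first hole, and let $\lambda_j$ be the loop with holonomy $h_j$. On a thin annulus around $\lambda_j$ choose coordinates $(p,t)\in(-\delta,\delta)\times\RR/\ZZ$ in which $\alpha=dp\wedge dt$ and $\lambda_j=\{p=0\}$. Let $\chi(p)$ be a compactly supported function equal to 1 near $p=0$. The vector field $\chi(p)\partial_t$ preserves $\alpha$, and its time-one map is the identity near $\lambda_j$.

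Let $f_j$ be the time-one map of its horizontal lift. The bundle is flat over $\Pi$, so the lift lies in the kernel of $\Omega$ and its flow preserves $\Omega$. Hence $f_j$ is a symplectomorphism of $X_1$, supported over the annulus. Shrink $D$ until it lies in the region $\{\chi=1\}$ for every $j$. Over $D$ the map $f_j$ is parallel transport once around the loop, so it equals $\tau\times\id$ for $j=0$ and $h_j\times\id$ for $j\geq 1$. For $j\geq 1$ the annulus misses $\Delta$, so $f_j$ fixes $L$. This proves part (2).

Since $a$ separates $B$, each singular fibre has two components. Let $C_1$ and $C_2$ be the components into which $S_1^+$ degenerates. Transporting $S_1^+$ along the matching path sweeps out a 3-chain over $\Delta$ whose boundary, suitably oriented, is $L+C_1-C_2$. Every $f_j$ fixes $C_1$ and $C_2$ and preserves the complement of $B\times D$. Thus $f(L)+C_1-C_2$ also bounds in this complement. This proves part (3).\qed

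\section{Proof of theorem \ref{realthm}}\label{realprf}

Give $B\times T^2$ a product symplectic form and let $g,g'$ be dual curves in $T^2$. The tori $d\times g$ and $e_2\times g'$ are disjoint and Lagrangian, with duals $m\times g'$ and $e_2^*\times g$. Apply lemma \ref{kill} near $B\times(g\cup g')$ to obtain a manifold $X_2$. If $T^2$ has large area then $X_2$ contains an unmodified product $B\times D'$, where $D'$ is a disc strictly containing a copy of $D$. We have
\[\pi_1(X_2\setminus B)=\pi_1(B)/\ncl{d,e_2},\]
and the meridian of $B$ is trivial in this group.

Identify $D$ with a round disc. For a symplectomorphism $\phi$ of $B$, let $X(\phi)$ be the symplectic sum of $X_1$ and $X_2$ along $B$ with twisting $\phi$. That is, delete the two central fibres and identify $(b,z)\in X_2$ with $(\phi(b),I(z))\in X_1$, where $I$ is the area-preserving inversion of the punctured disc. The sphere $L$ lies in every $X(\phi)$. By proposition \ref{block}(1) and van Kampen's theorem, for $\phi\in\mE$ we have
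\begin{equation}\label{pi1sum}
\pi_1(X(\phi)\setminus L)=G/\ncl{\rho(\phi_*d)}.
\end{equation}
Here we used that $\phi$ fixes $e_2$ and $\rho(e_2)=1$.

Set $X=X(\id)$. The complement of $L$ in $X$ has fundamental group $G$, which is normally generated by the meridian. So $X$ is simply-connected.

For a word $W$ in the letters $f_0^{\pm1},\ldots,f_s^{\pm1}$, write $f_W$ for the corresponding symplectomorphism of $X_1$. Its restriction to $B\times D$ is $\phi_W\times\id$ for some $\phi_W\in\mE$.

\begin{lma}\label{reglue}
\begin{enumerate}
\item The maps $f_W$ on $X_1$ and $\id$ on $X_2$ define a symplectomorphism $X(\phi)\rightarrow X(\phi_W\phi)$. It fixes $L$ if $W$ does not involve $f_0$.
\item If $\psi$ is a Hamiltonian diffeomorphism of $B$ then the pairs $(X(\phi\psi),L)$ and $(X(\phi),L)$ are symplectomorphic.
\end{enumerate}
\end{lma}
\begin{proof}
Part (1) follows from the definition of the sum and proposition \ref{block}(2). For part (2) let $H_t$ generate $\psi$. Choose a cut-off function $\chi$ supported in $D'$ and equal to 1 near $D$. The time-one map of $\chi H_t$ is a symplectomorphism of $X_2$ which equals $\psi\times\id$ on $B\times D$. Together with the identity on $X_1$ it gives the required map.
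\end{proof}

Lift each generator of $G$ to $F$. By lemma \ref{slides} we can fix, for each lift $y$, a word in the $f_j$ whose restriction to $B$ represents $P_1(y)$. A word $w$ in the generators of $G$ now determines an element $x\in F$ with $\rho_0(x)=w$. By substitution it also determines a word $W$ such that $\phi_W$ represents $P_1(x)$. Define
\[L_w=f_W^{-1}(L)\subset X_1\setminus(B\times D)\subset X.\]
This is a Lagrangian sphere. It is the matching sphere over the image of the original matching path under an explicit product of twists of the base. By lemma \ref{reglue}(1) there is a symplectomorphism of pairs
\begin{equation}\label{pairs}
(X,L_w)\cong(X(\phi_W),L).
\end{equation}
We check the three assertions of the theorem.

\textbf{Homology:} The spheres $L_w$ are homologous by proposition \ref{block}(3).

\textbf{Fundamental group:} By (\ref{slideaction}), $\rho((\phi_W)_*d)=w^{-1}$. So (\ref{pi1sum}) and (\ref{pairs}) give $\pi_1(X\setminus L_w)\cong G/\ncl{w}$.

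\textbf{Equivalence:} Suppose $w=w'$ in $G$, and let $x'$ and $W'$ correspond to $w'$. Then $x'x^{-1}\in\ker\rho_0$, so $P_1(x'x^{-1})\in\mH_0$ by lemma \ref{slides}. Hence there is a word $V$, not involving $f_0$, such that $\phi_V\phi_W$ and $\phi_{W'}$ represent the same mapping class of $S$. Both lie in $\mE$, so they differ by a Hamiltonian diffeomorphism. Lemma \ref{reglue} and (\ref{pairs}) now give symplectomorphisms
\[(X,L_w)\cong(X(\phi_W),L)\cong(X(\phi_V\phi_W),L)\cong(X(\phi_{W'}),L)\cong(X,L_{w'}).\]
This completes the proof of theorem \ref{realthm}, and with it the proofs of theorems \ref{spherethm} and \ref{groupthm}.\qed

\begin{thebibliography}{99}
\bibitem{Auc}
D. Auckly, `Topologically knotted Lagrangians in simply connected four manifolds', arXiv:math/0310099.

\bibitem{Aur}
D. Auroux, `A stable classification of Lefschetz fibrations', {\em Geometry and Topology} 9 (2005) 203--217.

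\bibitem{BLW}
M. S. Borman, T.-J. Li and W. Wu, `Spherical Lagrangians via ball packings and symplectic cutting', {\em Selecta Mathematica} 20 (2014) 261--283.

\bibitem{Cas}
A. Casson, `Three lectures on new infinite constructions in 4-dimensional manifolds', {\em \`A la recherche de la topologie perdue} (eds L. Guillou and A. Marin), Progress in Mathematics 62 (Birkh\"auser, 1986).

\bibitem{DGI}
G. Dimitroglou Rizell, E. Goodman and A. Ivrii, `Lagrangian isotopy of tori in $S^2\times S^2$ and $\mathbb{C}P^2$', {\em Geometric and Functional Analysis} 26 (2016) 1297--1358.

\bibitem{EP}
Ya. Eliashberg and L. Polterovich, `The problem of Lagrangian knots in four-manifolds', {\em Geometric topology (Athens, GA, 1993)} (American Mathematical Society, 1997) pp. 313--327.

\bibitem{EKKOS}
H. Endo, M. Korkmaz, D. Kotschick, B. Ozbagci and A. Stipsicz, `Commutators, Lefschetz fibrations and the signatures of surface bundles', {\em Topology} 41 (2002) 961--977.

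\bibitem{Ev}
J. D. Evans, `Lagrangian spheres in Del Pezzo surfaces', {\em Journal of Topology} 3 (2010) 181--227.

\bibitem{FS}
R. Fintushel and R. Stern, `Invariants for Lagrangian tori', {\em Geometry and Topology} 8 (2004) 947--968.

\bibitem{GRW}
S. Galatius and O. Randal-Williams, `Homological stability for moduli spaces of high dimensional manifolds. II', {\em Annals of Mathematics} 186 (2017) 127--204.

\bibitem{Giv}
A. Givental, `Lagrangian imbeddings of surfaces and the open Whitney umbrella', {\em Functional Analysis and its Applications} 20 (1986) 197--203.

\bibitem{Gom}
R. Gompf, `A new construction of symplectic manifolds', {\em Annals of Mathematics} 142 (1995) 527--595.

\bibitem{GGS}
F. Gonz\'alez-Acu\~na, C. McA. Gordon and J. Simon, `Unsolvable problems about higher-dimensional knots and related groups', {\em L'Enseignement Math\'ematique} 56 (2010) 143--171.

\bibitem{Hi}
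R. Hind, `Lagrangian spheres in $S^2\times S^2$', {\em Geometric and Functional Analysis} 14 (2004) 303--318.

\bibitem{Ker}
M. Kervaire, `On higher dimensional knots', {\em Differential and combinatorial topology} (Princeton University Press, 1965) pp. 105--119.

\bibitem{LLW}
J. Li, T.-J. Li and W. Wu, `Symplectic Torelli groups of rational surfaces', arXiv:2212.01873.

\bibitem{McL}
M. McLean, `Computability and the growth rate of symplectic homology', preprint, 2011.

\bibitem{Mih}
K. A. Mihailova, `The occurrence problem for direct products of groups', {\em Doklady Akademii Nauk SSSR} 119 (1958) 1103--1105.

\bibitem{Mil}
C. F. Miller III, `Decision problems for groups: survey and reflections', {\em Algorithms and classification in combinatorial group theory}, MSRI Publications 23 (Springer, 1992) pp. 1--59.

\bibitem{NW}
A. Nabutovsky and S. Weinberger, `Algorithmic unsolvability of the triviality problem for multidimensional knots', {\em Commentarii Mathematici Helvetici} 71 (1996) 426--434.

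\bibitem{Pol}
L. Polterovich, `The surgery of Lagrange submanifolds', {\em Geometric and Functional Analysis} 1 (1991) 198--210.

\bibitem{Pow}
J. Powell, `Two theorems on the mapping class group of a surface', {\em Proceedings of the American Mathematical Society} 68 (1978) 347--350.

\bibitem{Sei99}
P. Seidel, `Lagrangian two-spheres can be symplectically knotted', {\em Journal of Differential Geometry} 52 (1999) 145--171.

\bibitem{Sei03}
P. Seidel, `A long exact sequence for symplectic Floer cohomology', {\em Topology} 42 (2003) 1003--1063.

\bibitem{Sei08}
P. Seidel, `A biased view of symplectic cohomology', {\em Current developments in mathematics, 2006} (International Press, 2008) pp. 211--253.

\bibitem{Sim}
J. Simon, `Wirtinger approximations and the knot groups of $F^n$ in $S^{n+2}$', {\em Pacific Journal of Mathematics} 90 (1980) 177--190.

\bibitem{Vid}
S. Vidussi, `Lagrangian surfaces in a fixed homology class: existence of knotted Lagrangian tori', {\em Journal of Differential Geometry} 74 (2006) 507--522.
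\end{thebibliography}
\end{document}
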